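\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{tm}{Theorem}
\newtheorem{proposition}[tm]{Proposition}
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{corollary}[tm]{Corollary}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\cusps}{\mathrm{cusps}}
\newcommand{\dia}[1]{\langle #1\rangle}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Norm}{Nm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tate}{Tate}

\begin{document}

\title[Ruling out torsion groups without a rank hypothesis]{Ruling out torsion groups of elliptic curves without a rank hypothesis}
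\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The criterion of Bruin and Najman excludes a torsion group over a number field $K$ by combining a local condition at a prime $\ell$ with conditions on a modular curve, whose Jacobian must have rank $0$. We replace all the conditions on the modular curve by an inequality that is essentially linear in $d=[K:\Q]$. For fields with bounded residue fields above $\ell$ and arbitrary ramification, this gives the conjectured bounds $O(d\log\log d)$ for the torsion prime to $\ell$ and $O(d)$ for torsion primes. If $\ell$ is totally ramified, the torsion primes are $O(d^{3/4+\epsilon})$.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Building on work of Mazur \cite{maz} and Kamienny \cite{kam}, Merel \cite{mer} bounded the order of $E(K)_\tors$ in terms of $d$ alone. The possible groups have by now been listed for $d\le6$; see \cite{naj} and the references there.

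For large $d$, Hindry and Silverman \cite{hs} proved that $\#E(K)_\tors=O(d\log d)$ when $j(E)$ is integral, and asked whether
\begin{equation}
\label{eq:hs}
\#E(K)_\tors=O(d\log\log d)
\end{equation}
holds in general. This is the true order of growth for curves with complex multiplication \cite{cp}. For a prime $p$ dividing $\#E(K)_\tors$, Oesterl\'e proved $p\le(1+3^{d/2})^2$ (see \cite{dkss}). Derickx and Stoll \cite{ds} deduced the linear bound $p\le3d+1$, for large $d$, from conjectures on the analytic ranks of newforms.

We write $C_n$ for a cyclic group of order $n$. The criterion of Bruin and Najman \cite[Theorem~1]{bn} for excluding $C_m\oplus C_n$ has two kinds of hypotheses. The local ones force $E$ to have multiplicative reduction at all primes of $K$ above a given prime. The others concern $X_1(m,n)$ or a quotient of it: its gonality, the rank and $2$-torsion of its Jacobian, and the splitting of primes in the fields of definition of its cusps. The rank has to be $0$, which confines the criterion to small levels.

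In this paper we keep the local hypothesis, imposed above a rational prime $\ell$, and replace all the others by a lower bound for $n$ of the size predicted by \eqref{eq:hs}. For prime order the bound is linear in $d$. It is sublinear if, in addition, $K$ has boundedly many primes above $\ell$. We do not prove \eqref{eq:hs} for all fields, because the local hypothesis is essential to our method.

The rank hypothesis is removed as in \cite{mer}, by passing to the largest quotient of the Jacobian of analytic rank $0$. One must then prove that certain Hecke translates of the modular symbol $\{0,\infty\}$ are linearly independent modulo $\ell$. On $X_0(N)$, Parent \cite{par1} did this for prime powers $N\gg d^6$, and VanderKam \cite{vdk} reached $N\gg d^{2+\epsilon}$ in characteristic $0$. The corresponding condition on $X_1(N)$, which also involves diamond operators, was used in \cite{par2,dkss} and checked by computer for small $d$. Our contribution is to prove it for all $N\gg d\log\log d$, in every characteristic. As in \cite{mer,par1}, we do so by intersecting modular symbols with suitable paths.

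In Section~\ref{sec:main} we state the criterion and reduce it to two propositions. These are proved in Sections \ref{sec:all}--\ref{sec:few}.\section{Main results}
\label{sec:main}

\begin{notation}
For a prime $\fp$ of $K$, the residue field is $k(\fp)$ and its order is $\Norm(\fp)$. The letter $\pi$ always denotes a prime number. We put
$$
\Lambda(x)=\max_{k\le x}\,k/\varphi(k)\ll\log\log(3x).
$$
We use the model of $X_1(N)$ over $\Q$ that classifies elliptic curves with an embedding of $\mu_N$, so that the cusps $\dia b\infty$ are rational. Subsets $B$ of $(\Z/N\Z)^\times/\{\pm1\}$ are identified with sets of representatives.
\end{notation}

\begin{tm}
\label{thm:main}
There are an absolute constant $c$ and constants $c_1,c_2,\ldots$ with the following property. Let $K$ be a number field of degree $d$, let $A=C_m\oplus C_n$ with $m\mid n$, and let $\ell\nmid n$ be a prime. Put
$$
h=\gcd\Bigl(n,\ \lcm_{\fp\mid\ell}\,2(\Norm(\fp)^2-1)\Bigr),\qquad N=n/h,
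$$
and let $\ell_0\le\ell$ be the least prime not dividing $N$. Assume that for every prime $\fp\mid\ell$ of $K$, no elliptic curve over $k(\fp)$ has a group of rational points containing $A$. Assume also one of the following:
\begin{itemize}
\item[i)] $N>1536\,\ell_0^2\,\Lambda(N^3)\,d$;
\item[ii)] $N$ is prime and $N>cd$;
\item[iii)] $N$ is prime, $K$ has at most $r$ primes above $\ell$, and
$$N>c_r\bigl(d\log^6(2d)\bigr)^{3r/(3r+1)}.$$
\end{itemize}
Then $A$ does not embed in $E(K)$ for any elliptic curve $E$ over $K$.
\end{tm}

The theorem rests on the next two propositions.

\begin{proposition}
\label{prop:indep}
Let $B\subseteq(\Z/N\Z)^\times/\{\pm1\}$, let $d_b\ge1$ be integers for $b\in B$, and let $D=\sum_bd_b$. Suppose that
\begin{itemize}
\item[i)] $N>256\,\Lambda(N^3)\,D$, or
\item[ii)] $N$ is prime and $N>c_0D$, for a suitable absolute constant $c_0\ge256$.
\end{itemize}
Then for every field $\F$, the classes $\dia bT_j\{0,\infty\}$ with $b\in B$ and $1\le j\le d_b$ are linearly independent in $H_1(X_1(N),\cusps;\F)$.
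\end{proposition}

\begin{proposition}
\label{prop:forms}
Let $r\ge1$, and let $p$ be a prime that is large enough in terms of $r$. Let $B_0\subseteq\F_p^\times/\{\pm1\}$ have at most $r$ elements, let $B=B_0\cup2B_0\cup4B_0$, and let $b_0\in B$. Let $M$ be an integer with
$$
p/\log p\le M\le p^{1+1/(3r)}/\log^6p.
$$
Then there is a linear combination $F$ of products of two Eisenstein series of weight~$1$ on $\Gamma_1(p)$ such that
$$
\dia{b_0}F\in q^M+q^{M+1}\Z[[q]],\qquad \dia bF\in q^{M+1}\Z[[q]]\quad(b\in B,\ b\ne b_0).
$$
\end{proposition}

Before deducing Theorem~\ref{thm:main}, we prove two lemmas. In both, we assume its hypotheses and suppose that $A\subseteq E(K)$. We take the constants large enough to ensure $N\ge5$. The first lemma refines \cite[Lemma~2]{bn}.

\begin{lemma}
\label{lem:local}
There is a point $z\in X_1(N)(K)$ that, over each completion $K_\fp$ with $\fp\mid\ell$, has the form $\dia{b_\fp}\Tate(q_\fp)$ with $q_\fp\in K_\fp$ and $0<|q_\fp|<1$. Here $\Tate(q)$ is $\Gm/q^\Z$ with its natural embedding of $\mu_N$.
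\end{lemma}

\begin{proof}
Since $\ell\nmid n$, the group $A$ injects into the special fibre of the N\'eron model at $\fp$. The reduction is not good, by hypothesis. Additive reduction would give $n\le4$. Non-split multiplicative reduction would give $n\mid2(\Norm(\fp)+1)$, hence $N=1$. So $E$ is a Tate curve over $K_\fp$.

Let $P\in A$ have order $n$. The inverse image of $\Z P$ in $K_\fp^\times$ is the product of an infinite cyclic group and a group $\mu_{h'}$. Here $h'$ divides both $n$ and $\Norm(\fp)-1$, so $h'\mid h$. Thus $\mu_{h'}$ lies in the subgroup $H\subseteq\Z P$ of order $h$. Identifying $\Gm/\mu_{h'}$ with $\Gm$, we see that the isogeny $E/H\to E/\Z P$ becomes the natural map $\Gm/q_\fp^{N\Z}\to\Gm/q_\fp^\Z$ for some $q_\fp$. The kernel of the dual isogeny is therefore the subgroup $\mu_N$ of $\Gm/q_\fp^\Z$. Over $K$, the image of $P$ and the Weil pairing give an isomorphism of $\mu_N$ with this kernel. This defines $z$.
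\end{proof}

The second lemma is the formal immersion argument of Mazur and Kamienny, written with $\ell$-adic integrals.

\begin{lemma}
\label{lem:relation}
Let $B=\{\ell_0^ib_\fp: \fp\mid\ell,\ 0\le i\le2\}$. There is an $\ell$-adically convergent series
$$
t=\sum_{b\in B}\sum_{j\ge1}c_{b,j}\dia bT_j,\qquad c_{b,j}\in\Z_\ell,
$$
with the following properties.
\begin{itemize}
\item[a)] Some $c_{b,j}$ is a unit. There are integers $d_b\le2\ell_0^2d$, with $\sum_bd_b\le6\ell_0^2d$, such that $\ell\mid c_{b,j}$ for $j>d_b$.
\item[b)] We have $t\{0,\infty\}=0$ in $H_1(X_1(N),\cusps;\Z_\ell)$.
\item[c)] If $N$ is prime, then $t$ kills every linear combination of products of two Eisenstein series of weight $1$ on $\Gamma_1(N)$ that has a rational $q$-expansion.
\end{itemize}
\end{lemma}

\begin{proof}
Write $S_2(\Gamma_1(N),\Q)=S^0\oplus S^1$, where $S^0$ comes from the newforms $f$ of level dividing $N$ with $L(f,1)\ne0$, and $S^1$ from the others. This decomposition is defined over $\Q$ by \cite{shi}, and is stable under all Hecke operators. By Kato \cite[Corollary~14.3]{kato}, the quotient of $J_1(N)$ with cotangent space $S^0$ has finitely many rational points.

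Let $\dia{b_i}\Tate(q_i)$, for $1\le i\le d$, be the images of $z$ under the embeddings $K\to\overline\Q_\ell$. Their sum minus $\sum_i\dia{b_i}\infty$ is a $\Q$-rational divisor of degree $0$. The $\ell$-adic integral of any $f\in S^0$ over this divisor therefore vanishes. As $X_1(N)$ has good reduction at $\ell$, we may integrate termwise in each residue disc, and we get
$$
\sum_i\sum_{j\ge1}a_j(\dia{b_i}f)\,q_i^j/j=0.
$$
For each $b$ among the $b_i$, the number $\sum_{b_i=b}q_i^j/j$ is the coefficient of $X^j$ in $-\log P_b$, where
$$
P_b=\prod_{b_i=b}(1-q_iX)\in1+\ell X\Z_\ell[X].
$$
Write $P_b=1+\ell^sQ$ with $s\ge1$ and $\ell\nmid Q$. Then $\ell^{-s}\log P_b$ is congruent modulo $\ell$ to $Q$, or to $Q-Q^2$ if $\ell^s=2$. In both cases its reduction is a non-zero polynomial of degree at most $2\deg P_b$.

Dividing by the smallest of the powers $\ell^s$, we obtain a series $t_0$ in the operators $\dia bT_j$ such that $a_1(t_0f)=0$ for all $f\in S^0$. Modulo $\ell$ it is non-zero and involves only $j\le2\deg P_b$. Since $S^0$ is Hecke stable, $t_0$ kills $S^0$. Put
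$$
\eta=(T_{\ell_0}-\ell_0-\dia{\ell_0})(T_{\ell_0}-1-\ell_0\dia{\ell_0}),\qquad t=\eta t_0,
$$
and expand $t$ using $T_{\ell_0}T_j=T_{\ell_0j}+\ell_0\dia{\ell_0}T_{j/\ell_0}$, where the last term is omitted if $\ell_0\nmid j$. Modulo $\ell$, a term of $t_0$ with the largest index $j$ gives a term of $t$ with index $\ell_0^2j$ and the same coefficient. As $\sum_b\deg P_b=d$, this proves a).

The two factors of $\eta$ kill the cusps $\infty$ and $0$, respectively, so $\eta\{0,\infty\}$ is a cycle. Every form in $S^1$ has integral $0$ over this cycle. Hence the annihilator of $S^0$ in the rational Hecke algebra kills it, and this remains true after tensoring with $\Q_\ell$. Since the homology is torsion free, b) follows.

If $N$ is prime, then $\eta$ kills all Eisenstein series of weight $2$. By a theorem of Borisov and Gunnells \cite{bg}, a product of two Eisenstein series of weight $1$ on $\Gamma_1(N)$ is the sum of an Eisenstein series and a combination of newforms with $L(f,1)\neq0$. This gives c).
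\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $A\subseteq E(K)$, and reduce the relation in Lemma~\ref{lem:relation}\,b) modulo $\ell$. In case i), this contradicts Proposition~\ref{prop:indep}\,i). If $N$ is prime, then $\ell_0=2$, so case ii) follows in the same way with $c=24c_0$.

In case iii), we may assume that $N$ is large in terms of $r$. Choose a unit $c_{b_0,M}$ with $M$ maximal. Proposition~\ref{prop:indep}\,ii), with all $d_b$ equal to $M$, shows that $M\ge N/(3rc_0)\ge N/\log N$. If $c_r$ is large enough, we also have $M\le8d\le N^{1+1/(3r)}/\log^6N$. For the form $F$ of Proposition~\ref{prop:forms}, Lemma~\ref{lem:relation}\,c) now gives
$$
0=a_1(tF)=\sum_{b,j}c_{b,j}\,a_j(\dia bF)\equiv c_{b_0,M}\pmod\ell,
$$
which is absurd.
\end{proof}

\begin{corollary}
\label{cor}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$, let $\ell$ be a prime, and suppose that $\Norm(\fp)\le Q$ for all $\fp\mid\ell$.
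\begin{itemize}
\item[i)] The part of $E(K)_\tors$ prime to $\ell$ has order $O_Q(d\log\log(3d))$.
\item[ii)] Every prime dividing $\#E(K)_\tors$ is at most $\max\{cd,(1+\sqrt Q)^2\}$.
\item[iii)] If $\ell$ is totally ramified in $K$, then every such prime is at most
$$\max\{c_1d^{3/4}\log^{9/2}(2d),\ (1+\sqrt\ell)^2\}.$$
\end{itemize}
\end{corollary}

\begin{proof}
For i), let $A=C_m\oplus C_n$ be the group in question. By the Hasse bound we may assume the local hypothesis of Theorem~\ref{thm:main}. The Weil pairing gives $m\mid\Norm(\fp)-1$, so $m$, $h$ and $\ell_0$ are bounded in terms of $Q$. Condition i) of the theorem fails, which bounds $N$ as required. For ii) and iii), take $A=C_p$ with $p>(1+\sqrt Q)^2$. Then $p\ne\ell$, the local hypothesis holds, and $h=1$.
\end{proof}

For example, the torsion primes over $\Q(\sqrt[d]2)$ are $O(d^{3/4+\epsilon})$. We do not know the best exponent in iii), but it is at least $1/2$. Indeed, for $d\ge p^2/12$ and $p\ge5$, Riemann--Roch gives a function on $X_1(p)$ over $\Q$ with polar divisor $d\cdot\infty$. Consider its fibre over a rational number whose $\ell$-adic valuation is very negative and prime to $d$. The $q$-expansion shows that this fibre is a non-cuspidal point of degree $d$, in whose field $\ell$ is totally ramified.

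For the small levels at which the Jacobian has rank $0$, the criterion of \cite{bn} remains numerically stronger than Theorem~\ref{thm:main}.

\section{Results for all levels}
\label{sec:all}

In this section we prove Proposition~\ref{prop:indep}\,i). Everything before \S\ref{ss:spacing} also applies in case ii). Suppose that
$$
\Theta=\sum_{b\in B}\sum_{j\le d_b}c_{b,j}\dia bT_j\{0,\infty\}
$$
is zero in homology, with $c_{b,j}\in\F$ not all zero. Note that $d_b<N/2$.

The idea is that $\Theta$ is the boundary of a piecewise constant function. Near any cusp, this function vanishes on most edges of the Farey tessellation. Near a suitable cusp, however, it has too many well separated jumps for that to be possible.

\subsection{The geodesics}

Let $\Delta(b,j)$ be the set of integer matrices of determinant $j$ with first column congruent to $(b^{-1},0)$ modulo $N$. The operator $\dia bT_j$ is given by $\Gamma_1(N)\backslash\Delta(b,j)$. Since $\Gamma_1(N)$ acts freely on the upper half-plane, $\Theta$ lifts to the locally finite sum of geodesics
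$$
\sum_{b,j}c_{b,j}\sum_{\delta\in\Delta(b,j)}\delta\{0,\infty\}.
$$
Let $\gamma\in\SL_2(\Z)$ have bottom row $(u,v)$ modulo $N$. We call $u$ the denominator of the cusp $\gamma\infty$; it is defined up to sign. The set $\gamma^{-1}\Delta(b,j)$ consists of the integer matrices
\begin{equation}
\label{eq:chart}
\begin{pmatrix}x_2&y_1\\-x_1&y_2\end{pmatrix}
\quad\text{with}\quad x_1y_1+x_2y_2=j,\quad (u,v)\equiv b(x_1,x_2)\pmod N.
\end{equation}
After translation by $\gamma^{-1}$, the corresponding geodesic runs from $y_1/y_2$ to $-x_2/x_1$. We call the translated picture the \emph{chart} $(u,v)$.

A geodesic starts at $\gamma\infty$ exactly when $y_2=0$. In that case $x_1\mid j$, so $u\ne0$ and $\gcd(u,N)\le j$. Every geodesic ends at a cusp with denominator $0$, so none occurs with both orientations.

Let $\cG$ be the set of geodesics whose total coefficient is non-zero. It is not empty. To see this, take $c_{b_0,M}\ne0$ with $M$ maximal, and consider $\{1/M,\infty\}$ in the chart $(0,b_0)$. It requires $x_1=0$ and $M\mid y_2$, hence $j=M$, $x_2=\pm1$ and $b=b_0$. So it occurs exactly once.

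Among the denominators of the starting points of members of $\cG$, we fix one, $u$, for which $g=\gcd(u,N)$ is minimal. Then every member of $\cG$ arises from a pair $(b,j)$ with $j\ge g$. Define subsets of $\Z/N\Z$ by
$$
S=\{bx: b\in B,\ d_b\ge g,\ |x|\le d_b\},\qquad V=\{v:\gcd(v,g)=1\}.
$$
We have
\begin{equation}
\label{eq:sizes}
\#V=N\varphi(g)/g\ge\varphi(N),\qquad \#(S\cap V)\le4D\varphi(g)/g.
\end{equation}

The chain $\Theta$ has intersection number $0$ with every loop in $Y_1(N)$. Hence there is a $\Gamma_1(N)$-invariant, locally constant, $\F$-valued function $\Phi$ on the complement of the geodesics in $\cG$ that jumps across each of them by its coefficient. We write $\Phi_{u',v'}$ for this function in the chart $(u',v')$. Then
\begin{equation}
\label{eq:moves}
\Phi_{u',v'}(z+1)=\Phi_{u',v'+u'}(z),\qquad \Phi_{u',v'}(-1/z)=\Phi_{v',-u'}(z).
\end{equation}

\subsection{Vanishing on most edges}

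Consider a chart $(u',v')$ with $u'\notin S$. Every member of $\cG$ has $|x_1|>j$ there. Thus $y_2\ne0$, and the geodesic is a semicircle of diameter $j/|x_1y_2|<1$. It does not meet the imaginary axis, for otherwise $x_1y_1$ and $x_2y_2$ would both be positive, and then $|x_1|<j$. So $\Phi_{u',v'}$ takes a constant value $\phi(u',v')$ on the union of the imaginary axis and the region $\operatorname{Im}z\ge1$.

By \eqref{eq:moves}, $\phi(u',v')$ depends on $v'$ only modulo $\gcd(u',N)$, and $\phi(u',v')=\phi(v',-u')$ if also $v'\notin S$. Consequently $\phi(u',v')$ has the same value for all units $u'\notin S$ and all $v'$. Subtracting a constant from $\Phi$, we make this value $0$.

Call $v\in V$ \emph{good} if $v\notin S$ and there is a unit $u'\notin S$ with $u'\equiv u$ modulo $\gcd(v,N)$. Call it \emph{bad} otherwise. For good $v$, the value of $\Phi_{u,v}$ on the whole imaginary axis is
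$$
\phi(v,-u)=\phi(v,-u')=\phi(-u',-v)=0.
$$

We claim that
\begin{equation}
\label{eq:bad}
\frac{\#\{v\in V\text{ bad}\}}{\#V}\le\frac{8D\varphi(g)}{g\,\varphi(N)}.
\end{equation}
Let $v$ be uniformly distributed in $V$, and $u'$ in $(\Z/N\Z)^\times$. A prime dividing $g$ never divides $v$. If $\pi\nmid g$ and $\pi^i\mid N$, then $\pi^i\mid v$ has probability $\pi^{-i}$, while $\pi^i\mid u'-u$ has the larger probability $1/\varphi(\pi^i)$. Working prime by prime, we can therefore choose a joint distribution of $v$ and $u'$ for which $\gcd(v,N)$ always divides $u'-u$. If $v$ is bad, then $v$ or $u'$ lies in $S\cap V$. So \eqref{eq:bad} follows from \eqref{eq:sizes}.

\subsection{The jumps near the cusps with denominator $u$}

Consider the compact group
$$
\cH=(\Z/N\Z\times\R)/\Z(u,-1).
$$
Its group of components is $\Z/g\Z$, and each component is a circle of length $N/g$. Let $\cH^0$ be the identity component, and let $\cH^*$ be the image of $V\times\R$. The points $(v,0)$ with $v\in V$ are spaced at distance $1$ along $\cH^*$. We regard points on different components as infinitely far apart.

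By \eqref{eq:moves}, $\Psi(v,x)=\Phi_{u,v}(x+iy)$ defines a step function on $\cH^*$. We take $y>D$, so that its jumps come only from vertical geodesics. Since $u\ne0$, these are the solutions of \eqref{eq:chart} with $y_2=0$.

An element $b\in B$ contributes such solutions only if $u\equiv bx_b$ for some integer $x_b$ with $0<|x_b|\le d_b$. This integer is unique, and after changing the sign of $b$ we may assume it is positive. The contribution of $b$ then has the same coefficient $\sum_{x_b\mid j}c_{b,j}$ at each of the points $(bx_2,-x_2/x_b)$ in $\cH^*$. These are the points of $\cH^*$ in the cyclic group generated by $(b,-1/x_b)$. This group has order $x_b$ and maps onto $\Z/g\Z$.

Let $\cR\subset\cH^*$ be the set where $\Psi$ has a non-zero jump, and put $\nu=\#\cR$. By the choice of $u$ and the description just given,
\begin{equation}
\label{eq:nu}
1\le\nu\le D\varphi(g)/g.
\end{equation}
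Whether a point lies in $\cR$ depends only on the group it generates. So $\cR$ is the disjoint union of the sets of generators of certain cyclic groups. Each of these groups maps onto $\Z/g\Z$, and its order $x$ satisfies $x<N$ and $\gcd(x,N)=g$.

Call $\lambda>0$ \emph{admissible} if at least half of the points of $\cR$ are at distance more than
$$
\rho=\#V/(4\lambda\nu)
$$
from all other points of $\cR$. We claim that every admissible $\lambda$ satisfies
\begin{equation}
\label{eq:key}
\varphi(N)\le256\,\lambda D\varphi(g)/g.
\end{equation}
If $\rho<1$, this follows from \eqref{eq:sizes} and \eqref{eq:nu}. Let $\rho\ge1$. The jumps around a circle add up to $0$, so no component contains exactly one point of $\cR$. Each of our well separated points is therefore an end of two arcs of $\cH^*\setminus\cR$ of length more than $\rho$, and $\Psi\ne0$ on at least one of them. This gives at least $\nu/4$ such arcs with $\Psi\ne0$. Each contains at least $\rho/2$ points $(v,0)$, and these $v$ are bad. So the proportion of bad $v$ is at least $1/(32\lambda)$, and \eqref{eq:bad} gives \eqref{eq:key}.

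\subsection{Spacing of the jumps}
\label{ss:spacing}

Let $Z$ and $Z'$ be two of the cyclic groups above, possibly equal. Let $x$ and $x'$ be their orders, and put $w=\#(Z\cap Z')$. The group $(Z+Z')\cap\cH^0$ has order $xx'/(wg)$. It therefore has at most $2\rho xx'/(wN)$ non-zero elements within distance $\rho$ of $0$.

Each such element is a difference of a generator of $Z$ and a generator of $Z'$ in at most
$$
w\prod_{\pi\mid\gcd(x,x'),\ \pi\nmid g}(1-1/\pi)
$$
ways. Indeed, the count is a product over the primary components, and the factor at $\pi$ is at most the $\pi$-part of $w$. If $\pi\nmid g$, both $\pi$-primary components lie in the circle $\cH^0$, so one contains the other. A representation is then determined by a generator of the smaller one.

As $g$ divides $x$ and $x'$, the number of pairs of generators at non-zero distance at most $\rho$ is thus bounded by
$$
\frac{2\rho}{\#V}\,\varphi(x)\varphi(x')\,\frac{xx'}{\varphi(xx')}.
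$$
Let $\lambda$ be the largest of the ratios $xx'/\varphi(xx')$. Summing over $Z$ and $Z'$, we find at most $2\rho\lambda\nu^2/\#V=\nu/2$ close ordered pairs. So $\lambda$ is admissible.

The primes dividing both $N$ and $xx'$ are exactly those dividing $g$. For the maximizing $x$ and $x'$, inequality \eqref{eq:key} therefore reads
$$
N\le256\,D\,\frac{Nxx'}{\varphi(Nxx')}\le256\,\Lambda(N^3)\,D.
$$
This contradiction proves Proposition~\ref{prop:indep}\,i).\qed

\section{Results for prime levels}
\label{sec:prime}

If $N$ is prime, then $g=1$ and $\cH$ is a single circle of length $N$. By \eqref{eq:key}, Proposition~\ref{prop:indep}\,ii) follows once we show that an absolute constant is admissible. This is an overlap problem of the kind that arises in the Duffin--Schaeffer conjecture.

\begin{lemma}
\label{lem:ds}
There is an absolute constant $\epsilon>0$ with the following property. Let $\cX$ be a non-empty finite set of positive integers, let $\cR$ be the set of points of $\R/\Z$ with order in $\cX$, and let $\nu=\#\cR$. Then at least half of the points of $\cR$ are at distance more than $\epsilon/\nu$ from all the others.
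\end{lemma}

\begin{proof}
For $x,x'\in\cX$, put
$$
f=\gcd(x,x'),\quad k=xx'/f^2,\quad T=\lcm(x,x')/\nu,\quad
\Pi=\prod_{\pi\mid k,\ \pi>T}(1+1/\pi).
$$
We first count close pairs, following Pollington and Vaughan \cite{pv}. Consider the pairs of points of orders $x$ and $x'$ with difference $\pm e/\lcm(x,x')$, for a fixed sign and $e\ge1$. There are none unless $\gcd(e,k)=1$. By the Chinese remainder theorem, their number is at most
$$
\varphi(f)\prod_{\pi\mid f,\ \pi\nmid ke}(1-1/\pi)\le\frac e{\varphi(e)}\,\varphi(f)\prod_{\pi\mid f,\ \pi\nmid k}(1-1/\pi).
$$
The standard upper bound for sums of multiplicative functions gives
$$
\sum_{e\le Y,\ \gcd(e,k)=1}\frac e{\varphi(e)}\ll Y\prod_{\pi\mid k,\ \pi\le Y}(1-1/\pi).
$$
Take $Y=\epsilon T$ with $\epsilon\le1/2$. By Mertens' theorem, the number of pairs at non-zero distance at most $\epsilon/\nu$ is
$$
\ll\frac\epsilon\nu\,\varphi(x)\varphi(x')\prod_{\pi\mid k,\ \pi>\epsilon T}(1+1/\pi)
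\ll\frac{\epsilon\log(1/\epsilon)}\nu\,\varphi(x)\varphi(x')\,\Pi.
$$
It therefore suffices to prove that
\begin{equation}
\label{eq:moment}
\sum_{x,x'\in\cX}\varphi(x)\varphi(x')\,\Pi\ll\nu^2.
\end{equation}

For pairs with $x,x'\le\nu/2$, we use the following result of Koukoulopoulos and Maynard. For $t\ge1$, the sum of $\varphi(x)\varphi(x')$ over the pairs with
\begin{equation}
\label{eq:km}
T\le t\quad\text{and}\quad\sum_{\pi\mid k,\ \pi\ge t}1/\pi\ge10
\end{equation}
is $O(\nu^2/t)$. This is \cite[Proposition~5.4]{km} for the function $\psi(x)=x/\nu$ on $\cX\cap[1,\nu/2]$; the normalization required there is met by also giving $\psi$ the value $1/2$ at a few large primes. If a pair satisfies \eqref{eq:km} for no $t=2^i$ with $i\ge0$, then $\Pi\ll1$. If $2^i$ is the largest such $t$, then $\Pi\ll i+1$. So these pairs contribute $O(\nu^2)$ to \eqref{eq:moment}.

Now fix $x>\nu/2$ and write $x'=fz$, so that $T=xz/\nu>z/2$. At most one prime factor of $z$ exceeds $T$. Hence $\Pi\ll\sum1/e$, where $e$ runs over the square-free divisors of $x/f$ composed of primes larger than $T$. Let $s$ be the sum of the reciprocals of these primes. The terms with at most three prime factors total at most $(1+s)^3$, while the whole sum is at least $\exp(s/2)$. It follows that
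$$
\Pi\ll1+\sum_{e\mid x/f,\ e>T^4}1/e.
$$
Therefore
$$
\sum_{x'\in\cX}\varphi(x')\,\Pi
\ll\nu+\sum_{e\mid x}\frac1e\sum_{f\mid x/e}\varphi(f)\sum_{z<e^{1/4}\nu/x}z
\le\nu+\frac{\nu^2}x\sum_{e\ge1}e^{-3/2}\ll\nu.
$$
Multiplying by $\varphi(x)$ and summing over $x$ completes the proof of \eqref{eq:moment}.
\end{proof}

Thus $\lambda=1/(4\epsilon)$ is admissible, and Proposition~\ref{prop:indep}\,ii) is proved.

\section{Results for fields with few primes above $\ell$}
\label{sec:few}

It remains to prove Proposition~\ref{prop:forms}. Applying a diamond operator, we may assume that $b_0=1$. Implied constants in this section depend on $r$, and $\|a\|$ is the least absolute value of an integer congruent to $a$ modulo $p$.

For $0<a<p$, let
$$
G_a=\frac12-\frac ap+\sum_{\substack{x\equiv a\bmod p\\ xy>0}}\sgn(x)\,q^{xy},
$$
where $x$ and $y$ are integers, and read the index modulo $p$. Then $G_{-a}=-G_a$. For odd $\chi$, the sum $\frac12\sum_a\chi(a)G_a$ is the usual Eisenstein series of weight $1$ and character $\chi$. So $G_a$ is an Eisenstein series on $\Gamma_1(p)$, and $\dia bG_a=G_{a/b}$.

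A product $G_uG_v$ contains terms $q^{x_1y_1+x_2y_2}$. We shall apply finite differences in $(u,v)$ that remove all the relevant directions $(y_1,y_2)$ except one. The same device produces the switching components of discrete tomography.

\subsection{Choice of $u$ and $v$}

Put $R=p/\log^2p$ and $R'=p/\log^4p$. For a prime $u\in[R,2R]$, write
$$
M=\kappa u+v,\qquad u\le v<2u.
$$
For large $p$ we have $\kappa\ge4$, and so $M<\frac32\kappa u$. We claim that $u$ can be chosen so that
\begin{equation}
\label{eq:uv}
\|u/b\|\ge2u\quad(b\in B,\ b\ne1),\qquad \|v/b\|\ge R'\quad(b\in B).
\end{equation}

Suppose that the first condition fails for $b$, so that $u\equiv bx$ with $|x|<2u$. As $b\ne\pm1$, we have $u\nmid x$. Fix one such pair $(u_0,x_0)$. Any other pair for the same $b$ satisfies $u_0x-ux_0=pz$ with $|z|\le16R^2/p$, and $z$ determines $u$ modulo $u_0$. So the first condition excludes $O(R^2/p)$ primes.

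The second condition excludes $O(R')$ values of $v$. Each of them comes from at most two primes $u$, because $u$ divides $M-v$ and $0<M-v<R^3$. In total $O(p/\log^4p)$ primes are excluded, out of $\gg p/\log^3p$. This proves the claim.

\subsection{Definition of $F$}

By Minkowski's theorem there is $\tau_0\in\F_p^\times$ with $\|\tau_0/b\|\le p^{1-1/r}$ for all $b\in B_0$. Put $\tau=4\tau_0$. For $b\in B$ we can then write $\tau/b\equiv\tau_b$ with $0<|\tau_b|\le4p^{1-1/r}$. Changing the sign of $\tau$ if needed, we assume $\tau_1>0$.

Let $W=2M/R'$, and define the Laurent polynomial
$$
U(X,Y)=(1-X)^2(1-Y)^2\prod(1-X^iY^j)=\sum_{\alpha,\beta}U_{\alpha\beta}X^\alpha Y^\beta.
$$
The product runs over the integer pairs with $ij\ne0$, $|i|+|j|\le W$ and $\kappa i+j>0$. We have $U_{00}=1$, and every other term of $U$ has $\kappa\alpha+\beta>0$. The product has at most $W^2$ factors, so all exponents of $U$ are at most $2W^3$ in absolute value. Since $W\le2p^{1/(3r)}/\log^2p$, for large $p$ all terms satisfy
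\begin{equation}
\label{eq:window}
|\alpha\tau_b|,\ |\beta\tau_b|\le R'/4\qquad(b\in B).
\end{equation}
We set
$$
F=\sum_{\alpha,\beta}U_{\alpha\beta}\,G_{u+\alpha\tau}\,G_{v+\beta\tau}.
$$

\subsection{The expansions of $F$}

Let $b\in B$. By \eqref{eq:uv}, the classes $u/b$ and $v/b$ have representatives $u_b,v_b\in[R',p-R']$, and
$$
\dia bF=\sum_{\alpha,\beta}U_{\alpha\beta}\,G_{u_b+\alpha\tau_b}\,G_{v_b+\beta\tau_b}.
$$
By \eqref{eq:window}, all these indices lie strictly between $0$ and $p$. The constant terms of the two factors are thus affine functions of $\alpha$ and of $\beta$, respectively. Since $(1-X)^2(1-Y)^2$ divides $U$, they contribute nothing. What remains is
$$
\dia bF=\sum\sgn(x_1x_2)\,q^{x_1y_1+x_2y_2}\,U(q^{\tau_by_1},q^{\tau_by_2})\in\Z[[q]],
$$
summed over $x_1\equiv u_b$ and $x_2\equiv v_b$ with $x_1y_1>0$ and $x_2y_2>0$. The exponents occurring in a given summand are
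$$
|y_1|\,|x_1+\alpha\tau_b|+|y_2|\,|x_2+\beta\tau_b|.
$$

If $|y_1|+|y_2|>W$, these exponents exceed $\frac34WR'>M$. Suppose that $|y_1|+|y_2|\le W$ and $(y_1,y_2)$ is not a multiple of $(\kappa,1)$. Then $U$ has a factor with $(i,j)=\pm(y_2,-y_1)$, and the summand vanishes.

We are left with $(y_1,y_2)=e(\kappa,1)$ for a non-zero integer $e$. If $|x_1|\ge2u$, the exponents are at least $\kappa(2u-R'/4)\ge\frac32\kappa u>M$. Otherwise \eqref{eq:uv} forces $b=1$ and $x_1=u$, and hence $e>0$ and $x_2\ge v$. The exponents are then
$$
e\bigl(\kappa u+x_2+\tau_1(\kappa\alpha+\beta)\bigr)\ge M,
$$
with equality only for $e=1$, $x_2=v$ and $\alpha=\beta=0$. This single term has coefficient $1$. Proposition~\ref{prop:forms} follows, and with it Theorem~\ref{thm:main}.\qed

\end{document}
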